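\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\Spre}{S_{\textup{pre}}}
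\newcommand{\Smain}{S_{\textup{main}}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Selmer groups of twists and isogeny]{Selmer groups of quadratic twists determine an abelian variety up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an abelian variety over a number field is determined up to isogeny by the orders of the $2^k$-Selmer groups of its quadratic twists, even if these orders are only known up to a bounded factor for each $k$. The same holds for the $2^k$-torsion of Shafarevich--Tate groups. This answers the quadratic twist form, introduced by Mazur and Rubin, of an isogeny question of Parshin and Zarhin. No restriction is placed on the dimension, the endomorphisms, or the $2$-torsion.

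The result follows from a formula for how quickly the Selmer groups of the twists of one abelian variety can outgrow those of another. The growth rate recovers the dimension of the largest isogeny factor that the two varieties share.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper shows how to recover the isogeny class of an abelian variety from the $2$-power Selmer groups in its quadratic twist family. Most of our work goes into Theorem \ref{thm:separate}, which constructs twists where the Selmer group of one abelian variety is nearly as large as possible and that of another is comparatively small. We first describe the consequences of this construction.

\subsection{Selmer companions}

Let $A$ and $B$ be abelian varieties over a number field $K$. Parshin and Zarhin \cite{PZ} asked whether $A$ and $B$ must be isogenous if they have the same rank over every finite extension of $K$. Mazur and Rubin \cite{MR} introduced a version of this problem in which ranks are replaced by Selmer groups and finite extensions by quadratic twists. Write $A^{\chi}$ for the twist of $A$ by a continuous character $\chi\colon G_K \to \pm 1$. Two elliptic curves are \emph{$n$-Selmer companions} if their twists by $\chi$ have isomorphic $n$-Selmer groups for every $\chi$. They are \emph{near-companions} if this holds up to a kernel and cokernel of bounded order.

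For several fixed values of $n$, Mazur and Rubin found companions that are not isogenous. They conjectured that $n$-Selmer near-companions have isomorphic $n$-torsion. Together with Faltings' theorem \cite{Fal}, this predicts that curves which are near-companions for every power of $2$ are isogenous. Yu \cite{Yu} proved the conjecture for $n = 2$. Chiu \cite{Chiu} proved that two elliptic curves are isogenous if their $\ell$-Selmer groups have the same order for all but finitely many primes $\ell$ and over all finite extensions of $K$.

We prove the predicted isogeny in every dimension. Our results apply equally to Selmer groups and Shafarevich--Tate groups, so we use one symbol for both.

\begin{notat}
Throughout the paper, $\sS_k(A/K)$ denotes either $\Sel_{2^k}(A/K)$ or $\Sha(A/K)[2^k]$. Each statement holds for both choices. We omit the field when it is $K$.
\end{notat}

\begin{thm}
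\label{thm:main}
Let $A$ and $B$ be abelian varieties over a number field $K$. Suppose that, for infinitely many $k$, there is $C_k > 0$ such that
\[
C_k^{-1} \,\le\, \frac{\#\sS_k(A^{\chi})}{\#\sS_k(B^{\chi})} \,\le\, C_k \quad\text{for all }\, \chi\colon G_K \to \pm 1.
\]
Then $A$ and $B$ are isogenous over $K$.
\end{thm}

There is also a version for field extensions, in which only quadratic extensions are needed.

\begin{thm}
\label{thm:extensions}
Suppose that $\Sha(A/L)[2^{\infty}] \cong \Sha(B/L)[2^{\infty}]$ for every quadratic extension $L/K$, or that $\Sel_{2^{\infty}}(A/L) \cong \Sel_{2^{\infty}}(B/L)$ for every such $L$. Then $A$ and $B$ are isogenous over $K$.
\end{thm}

\begin{rmk}
These theorems concern isogeny classes. We do not prove the conjecture of Mazur and Rubin at a fixed level $n$, and we do not answer the original question about ranks.
\end{rmk}

\subsection{Comparing growth rates}

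Write $\omega(\chi)$ for the number of finite primes of $K$ where $\chi$ ramifies.

\begin{defn}
For $k \ge 1$, put
\[
\lambda_k(A, B) \,=\, \limsup_{\omega(\chi) \to \infty}\ \frac{1}{\omega(\chi)} \log_2 \frac{\#\sS_k(A^{\chi})}{\#\sS_k(B^{\chi})}.
\]
By Poincar\'e reducibility, there are $K$-isogenies
\begin{equation}
\label{eq:poincare}
A \sim C \times A_0 \quad\text{and}\quad B \sim C \times B_0 \quad\text{with}\quad \Hom_K(A_0, B_0) = 0.
\end{equation}
We define $d(A, B) = \dim A_0$. This is zero exactly when $A$ is an isogeny factor of $B$.
\end{defn}

\begin{thm}
\label{thm:growth}
For any abelian varieties $A$ and $B$ over $K$, we have
\[
\lambda_k(A, B) \,=\, 2k \cdot d(A, B) + O(1),
\]
where the implied constant does not depend on $k$.
\end{thm}

As a result, an inequality between Selmer groups is enough to produce a homomorphism.

\begin{cor}
\label{cor:factor}
The variety $A$ is an isogeny factor of $B$ over $K$ if and only if there is $C > 0$ such that
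\[
\#\sS_k(A^{\chi}) \,\le\, C^{\,\omega(\chi) + 1} \cdot \#\sS_k(B^{\chi}) \quad\text{for all } k \text{ and } \chi.
\]
\end{cor}

The upper bound in Theorem \ref{thm:growth} is elementary. The lower bound comes from the next theorem, where either variety may be zero.

\begin{thm}
\label{thm:separate}
Suppose $\Hom_K(A, B) = 0$. Then there is an integer $n \ge 1$ with the following property. For each $k \ge n$, there is $c > 0$ such that, for every $m \ge 1$, some character $\chi$ with $\omega(\chi) = m + k$ satisfies
\begin{align*}
\log_2 \#\Sha(A^{\chi})[2^k] \,&\ge\, 2km \dim A - c,\\
\log_2 \#\Sel_{2^k}(B^{\chi}) \,&\le\, 2nm \dim B + c,
\end{align*}
and $\rank A^{\chi}(K) \le c$.
\end{thm}

The point is that $n$ does not depend on $k$ and that $c$ does not depend on $m$.

\subsection{An outline of the proof}

For the characters we use, Selmer groups can be approximated by kernels of one square matrix $M$ over a finite group ring. The rows and columns of $M$ are indexed by the ramified primes, and the same matrix serves for both $A$ and $B$. Matrices of this kind go back to R\'edei. Ours is a version of the matrix of Fox derivatives of Koch's presentation for a Galois group with restricted ramification; see \cite{Koch, Mor}.

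Faltings' theorem supplies an element $\xi$ of the group ring that acts as $2^k$ on the torsion of $A$ and as $2^n$ on the torsion of $B$. Up to an error of bounded rank, we will arrange that $M$ has $\xi$ on the subdiagonal and has no other nonzero entry on or below the diagonal. This bounds the Selmer group of $B^{\chi}$ from above. Reciprocity will show that the entries above the diagonal kill $A[2^k]$, which bounds the Selmer group of $A^{\chi}$ from below.

The Chebotarev density theorem alone cannot prescribe these entries, since adding a new prime to $\chi$ changes all of them in a way that we do not control. To deal with this we use three techniques due to Smith \cite[Sections 7 and 8]{Smi}. First, the twist varies in a product of sets of primes, where a term involving $j$ extra coordinates is divisible by $2^j$. Second, one such term for each $j$ is prescribed by means of iterated commutators. Third, this term is chosen by Hoeffding's inequality so that the remaining terms cannot cancel it. We prove the versions of these techniques that we need. They let us prescribe $M$ one binary digit at a time.

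Smith uses these techniques to equidistribute Cassels--Tate pairings, under hypotheses on the module and its first Selmer group. We apply them to the entire matrix over the group ring, which is what lets us separate varieties that are congruent modulo a high power of $2$. The diagonal of $M$ cannot be prescribed. We absorb it into the error of bounded rank.

\subsection{Contents of the later sections}

Section \ref{sec:notation} fixes conventions, and Section \ref{sec:isogenies} reduces the results above to Theorem \ref{thm:separate}. Section \ref{sec:matrices} constructs the matrix $M$ and proves the reciprocity law for it. Section \ref{sec:grids} builds a grid of twists, and Section \ref{sec:digits} finds the required twist in this grid.

\section{Notation}
\label{sec:notation}

We write $G_K$ for the absolute Galois group of $K$. For a finite set $\sV$ of places, $G_{K, \sV}$ is the Galois group of the maximal extension of $K$ unramified outside $\sV$. Each place $v$ that we use comes with a chosen decomposition group $G_v \subseteq G_K$. All cocycles are continuous, and $Z^1(G, W)$ is the group of $1$-cocycles.

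For an odd prime $q$ of norm $Nq$, we write $\tau_q \in G_q$ for an element generating tame inertia and $\sigma_q \in G_q$ for a Frobenius element. The maximal pro-$2$ quotient of $G_q$ is generated by their images, subject to the single relation
\begin{equation}
\label{eq:tame}
\sigma_q \tau_q \sigma_q^{-1} = \tau_q^{Nq}.
\end{equation}

For a positive integer $E$, put $[E] = \{1, \dots, E\}$, and put $[0] = \emptyset$. Our reference for class field theory and Galois cohomology is \cite{NSW}.

\section{Selmer groups under isogeny}
\label{sec:isogenies}

For nontrivial $\chi$, let $K_{\chi}$ be the corresponding quadratic extension of $K$.

\begin{lem}
\label{lem:generators}
Given $A/K$, there is $c > 0$ such that $\sS_k(A^{\chi})$ is generated by at most $2\,\omega(\chi) \dim A + c$ elements for all $k$ and $\chi$. The group $\sS_k(A/K_{\chi})$ is generated by at most twice as many elements.
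\end{lem}

\begin{proof}
Let $\sV$ consist of the archimedean places, the places over $2$, and the places of bad reduction of $A$. Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $\sV$ and the ramified primes of $\chi$. Restriction to inertia gives
\[
\dim H^1(G, A[2]) \,\le\, 2\,\omega(\chi)\dim A + \dim H^1(G_{K, \sV}, A[2]).
\]

Let $C$ be either $A^{\chi}$ or the Weil restriction of $A$ from $K_{\chi}$ to $K$. Then $C[2]$ is either $A[2]$ or an extension of $A[2]$ by itself. The kernel of
\[
H^1(G, C[2^k]) \to H^1(G, C[2^{\infty}])
\]
is a quotient of $C(K)[2^{\infty}]$, and the $2$-torsion of the target is a quotient of $H^1(G, C[2])$. So $H^1(G, C[2^k])$ is generated by at most $2 \dim C + \dim H^1(G, C[2])$ elements. The same is true of its subquotient $\sS_k(C)$.
\end{proof}

Suppose $A \to A'$ and $A' \to A$ are isogenies whose compositions are multiplication by $N$. The kernels of the maps they induce between $\sS_k(A^{\chi})$ and $\sS_k(A'^{\chi})$ are killed by $N$. The lemma therefore gives
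\begin{equation}
\label{eq:isogeny}
\log_2 \#\sS_k(A^{\chi}) \,=\, \log_2 \#\sS_k(A'^{\chi}) + O(\omega(\chi) + 1).
\end{equation}
The Weil restriction of $A$ from $K_{\chi}$ is related to $A \times A^{\chi}$ by isogenies with $N = 2$, so we also have
\begin{equation}
\label{eq:weil}
\log_2 \#\sS_k(A/K_{\chi}) \,=\, \log_2 \#\sS_k(A) + \log_2 \#\sS_k(A^{\chi}) + O(\omega(\chi) + 1).
\end{equation}
In both estimates, the implied constant is independent of $k$ and $\chi$.

\begin{proof}[Proof that Theorem \ref{thm:separate} implies Theorem \ref{thm:growth}]
Choose isogenies as in \eqref{eq:poincare}. Since $\sS_k$ commutes with products, \eqref{eq:isogeny} gives
\[
\lambda_k(A, B) = \lambda_k(A_0, B_0) + O(1).
\]
Lemma \ref{lem:generators} gives
\[
-2k \dim B_0 \,\le\, \lambda_k(A_0, B_0) \,\le\, 2k \dim A_0.
\]
Now apply Theorem \ref{thm:separate} to $(A_0, B_0)$ and let $m$ tend to infinity. Since $\Sha[2^k]$ is a quotient of $\Sel_{2^k}$, we obtain
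\[
\lambda_k(A_0, B_0) \,\ge\, 2k \dim A_0 - 2n \dim B_0 \quad\text{for } k \ge n
\]
with either meaning of $\sS_k$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:growth} implies the other results of the introduction]
Under the hypothesis of Theorem \ref{thm:main}, we have $\lambda_k(A, B) = \lambda_k(B, A) = 0$ for infinitely many $k$. So $d(A, B) = d(B, A) = 0$, and $A$ and $B$ are isogenous.

For Theorem \ref{thm:extensions}, recall that $\Sel_{2^k}(A/L)$ surjects onto $\Sel_{2^{\infty}}(A/L)[2^k]$ with kernel of order at most $2^{2k \dim A}$. For the appropriate meaning of $\sS_k$, the ratio $\#\sS_k(A/K_{\chi})/\#\sS_k(B/K_{\chi})$ is thus bounded above and below for each fixed $k$. By \eqref{eq:weil}, both $\lambda_k(A, B)$ and $\lambda_k(B, A)$ are bounded independently of $k$. We again conclude that $d(A, B) = d(B, A) = 0$.

If $A$ is an isogeny factor of $B$, the inequality of Corollary \ref{cor:factor} follows from \eqref{eq:isogeny}. Conversely, that inequality gives $\lambda_k(A, B) \le \log_2 C$ for all $k$, so $d(A, B) = 0$.
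\end{proof}

\section{Matrices for Selmer groups}
\label{sec:matrices}

For the rest of the paper, we fix $A$ and $B$ with $\Hom_K(A, B) = 0$.

By Faltings \cite{Fal}, the rational Tate modules $V_2A$ and $V_2B$ are semisimple and have no common constituent. The image of $\QQ_2[G_K]$ in $\End V_2A \times \End V_2B$ therefore contains $(0, 1)$. Clearing denominators, we fix $n \ge 1$ and $y \in \Z_2[G_K]$ such that $y$ acts as $0$ on $T_2A$ and as $2^{n-1}$ on $T_2B$. This is the integer $n$ of Theorem \ref{thm:separate}.

\begin{notat}
\label{notat:setup}
Fix $k \ge n$, and put
\[
\xi = 2^k + 2\left(1 - 2^{k-n}\right) y.
\]
This element is divisible by $2$. It acts as $2^k$ on $T_2A$ and as $2^n$ on $T_2B$.

Let $\cO$ be the image of $\Z_2[G_K]$ in $\End T_2A$. It is a free $\Z_2$-module of finite rank. Let $\epsilon$ be the $2$-adic cyclotomic character. The adjoint of $g \in G_K$ under the Weil pairing of a polarization of $A$ is $\epsilon(g) g^{-1}$. So $\cO$ has an anti-involution $*$ with $g^* = \epsilon(g) g^{-1}$.

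Choose a finite Galois extension $F/K$ such that $G_F$ acts trivially on
\[
\mu_{2^{k+2}}, \quad A[2^{k+2}], \quad B[2^{k+2}], \quad\text{and}\quad \cO/2^{k+1}\cO.
\]
Put $\Gamma = \Gal(F/K)$ and $R = (\Z/2^{k+1}\Z)[\Gamma]$. Write $\pi\colon R \to \cO/2^{k+1}\cO$ for the natural surjection, and write $\xi$ also for its image in $R$.

Choose a finite set $\sV$ of places of $K$ containing the archimedean places, the places over $2$, the places ramified in $F$, and the places of bad reduction of $A$ and $B$. Enlarge $\sV$ so that the $\sV$-class groups of $K$ and $F$ are trivial and so that the images of the groups $G_v$ with $v \in \sV$ generate $\Gamma$. Let $F_1$ be the field obtained from $F$ by adjoining the square roots of all $\sV$-units of $K$.

From now on, \emph{bounded} means bounded in terms of these choices, and $O(1)$ has the corresponding meaning.
\end{notat}

\begin{defn}
A prime $q \notin \sV$ is \emph{admissible} if it splits completely in $F_1$. Every $\sV$-unit of $K$ is then a square modulo $q$. Class field theory gives a quadratic character $\chi_q$ of $G_K$ that is ramified exactly at $q$ and is trivial on $G_v$ for all $v \in \sV$. We choose $\sigma_q$ so that $\chi_q(\sigma_q) = 1$.

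For distinct admissible primes $p$ and $q$, the reciprocity law for $\chi_p \cup \chi_q$ gives
\begin{equation}
\label{eq:quadrec}
\chi_p(\sigma_q) = \chi_q(\sigma_p).
\end{equation}
A finite set $\sQ$ of admissible primes is \emph{unlinked} if $\chi_p(\sigma_q) = 1$ for all $p, q \in \sQ$.
\end{defn}

\subsection{The universal cocycle}

Fix an unlinked set $\sQ$. Let $\Delta$ be the elementary abelian $2$-group with basis $(t_q)_{q \in \sQ}$, and put $\Lambda = R[\Delta]$. The characters $\chi_q$ and the projection to $\Gamma$ define a surjection $G_K \to \Gamma \times \Delta$. It sends $\tau_q$ to $t_q$ and $\sigma_q$ to $1$ for $q \in \sQ$. In this way every left $\Lambda$-module is a $G_K$-module.

For a finite $\Lambda$-module $W$, put
\[
Z_{\sQ}(W) = \left\{\phi \in Z^1(G_{K, \sV \cup \sQ}, W) \,:\, \phi \text{ is zero on } G_v \text{ for all } v \in \sV\right\}.
\]

\begin{lem}
\label{lem:generate}
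Let $W$ be a finite $\Lambda$-module.
\begin{enumerate}
\item For $q \in \sQ$, evaluation at $(\tau_q, \sigma_q)$ identifies $Z^1(G_q, W)$ with the set of pairs $(u, w) \in W^2$ such that $(t_q - 1) w = 0$.
\item Every $\phi \in Z_{\sQ}(W)$ takes values in the $\Lambda$-submodule generated by the elements $\phi(\tau_q)$ with $q \in \sQ$.
\end{enumerate}
\end{lem}

\begin{proof}
A cocycle on $G_q$ corresponds to a homomorphism to the $2$-group $W \rtimes \langle t_q \rangle$. The relation \eqref{eq:tame} becomes
\[
w + u \,=\, u + \tfrac{1}{2}(Nq - 1)(1 + t_q) u + t_q w.
\]
Since $Nq \equiv 1 \bmod 2^{k+2}$, this gives (1).

For (2), we pass to a quotient and assume that every $\phi(\tau_q)$ is zero. Let $G$ be the image of $G_K$ in $W \rtimes (\Gamma \times \Delta)$, and let $P$ be the image of $G_F$. This is a $2$-group. Let $H \subseteq G$ be generated by the images of the $G_v$ with $v \in \sV$ and of the $\tau_q$ with $q \in \sQ$.

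The group $H$ surjects onto $\Gamma$. So $H \cap P$ contains the image of a decomposition group at every place of $F$ over $\sV$, and the image of an inertia group at every prime of $F$ over $\sQ$. A subgroup of index $2$ in $P$ containing $H \cap P$ would give an unramified quadratic extension of $F$ split over $\sV$, and there is no such extension. Hence $H = G$. Since $\phi$ is zero on $H$, it is zero.
\end{proof}

\begin{defn}
Let $(e_q)_{q \in \sQ}$ be the standard basis of $\Lambda^{\sQ}$. Let $\sK_{\sQ}$ be the submodule of elements $\sum_q \alpha_q e_q$ such that
\[
\sum_q \alpha_q \phi(\tau_q) = 0 \quad\text{for all finite } W \text{ and all } \phi \in Z_{\sQ}(W).
\]
Put $\sM_{\sQ} = \Lambda^{\sQ}/\sK_{\sQ}$.

Since $\Lambda^{\sQ}$ is finite, $\sK_{\sQ}$ is cut out by finitely many cocycles. Applying Lemma \ref{lem:generate} (2) to their direct sum, we obtain the \emph{universal cocycle}
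\[
\Phi_{\sQ} \in Z_{\sQ}(\sM_{\sQ}), \qquad \Phi_{\sQ}(\tau_q) = e_q.
\]
By the same lemma, composition with $\Phi_{\sQ}$ identifies $\Hom_{\Lambda}(\sM_{\sQ}, W)$ with $Z_{\sQ}(W)$.
\end{defn}

Given $\sQ' \subseteq \sQ$ with associated ring $\Lambda'$, define $\mathrm{pr}\colon \Lambda^{\sQ} \to (\Lambda')^{\sQ'}$ by sending $t_q$ to $1$ and $e_q$ to $0$ for each $q \notin \sQ'$.

\begin{lem}
\label{lem:lift}
For $g \in G_K$, every representative of $\Phi_{\sQ'}(g)$ in $(\Lambda')^{\sQ'}$ is the image under $\mathrm{pr}$ of a representative of $\Phi_{\sQ}(g)$.
\end{lem}

\begin{proof}
The cocycle $\Phi_{\sQ'}$ lies in $Z_{\sQ}(\sM_{\sQ'})$. So $\mathrm{pr}(\sK_{\sQ}) \subseteq \sK_{\sQ'}$, and the induced map carries $\Phi_{\sQ}$ to $\Phi_{\sQ'}$. In the other direction, the image of $\Phi_{\sQ}$ in $(\Lambda')^{\sQ'}/\mathrm{pr}(\sK_{\sQ})$ is unramified at the primes of $\sQ \setminus \sQ'$. So $\sK_{\sQ'} \subseteq \mathrm{pr}(\sK_{\sQ})$, and the lemma follows.
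\end{proof}

For each $q \in \sQ$, choose any representative
\[
D_q = \sum_{p \in \sQ} D_{qp}\, e_p \in \Lambda^{\sQ}
\]
of $\Phi_{\sQ}(\sigma_q)$. By Lemma \ref{lem:generate} (1), the element $(t_q - 1) D_q$ lies in $\sK_{\sQ}$. These account for all but a bounded number of the relations.

\begin{prop}
\label{prop:present}
There is a bounded integer $\rho$ such that $\sK_{\sQ}$ is generated by the elements $(t_q - 1) D_q$ together with $\rho$ further elements
\[
r_i = \sum_{p \in \sQ} r_{ip}\, e_p, \qquad i \in [\rho].
\]
In particular, $\rho$ does not depend on $\sQ$ or on the choice of the $D_q$.
\end{prop}

\begin{proof}
Let $\sM_1$ be the quotient of $\Lambda^{\sQ}$ by the elements $(t_q - 1) D_q$, and let $\sN$ be the kernel of $\sM_1 \to \sM_{\sQ}$. Put $G = G_{K, \sV \cup \sQ}$, and put $U = \FF_2[\Gamma]$ with the trivial action of $\Delta$. We first bound the order of $\Hom_{\Lambda}(\sN, U)$.

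Given $f$ in this group, form the pushout
\[
0 \to U \to \mathscr{E} \to \sM_{\sQ} \to 0,
\]
and let $\tilde e_q$ be the image of $e_q$ under $\sM_1 \to \mathscr{E}$. The obstruction to lifting $\Phi_{\sQ}$ to $\mathscr{E}$ lies in $H^2(G, U)$. It is trivial at $v \in \sV$, since $\Phi_{\sQ}$ is zero on $G_v$. It is trivial at $q \in \sQ$, since the pair $(\tilde e_q, \sum_p D_{qp} \tilde e_p)$ defines a local lift by Lemma \ref{lem:generate} (1).

Shapiro's lemma identifies $H^2(G, U)$ with $H^2(G_{F, \sV \cup \sQ}, \mu_2)$. The $(\sV \cup \sQ)$-class group of $F$ is trivial, so the Kummer sequence embeds this group in the Brauer group of the ring of $(\sV \cup \sQ)$-integers of $F$. That group embeds in the sum of the local Brauer groups over $\sV \cup \sQ$. So the obstruction vanishes, and there is a lift $\widetilde{\Phi} \in Z^1(G, \mathscr{E})$.

The map $Z^1(G, U) \to U^{\sQ}$ given by evaluation at the $\tau_q$ is surjective. Indeed, under Shapiro's lemma it records the ramification of a quadratic character of $G_F$ at the primes over $\sQ$, and each such prime is principal in the ring of $\sV$-integers of $F$. We may thus assume that $\widetilde{\Phi}(\tau_q) = \tilde e_q$ for all $q \in \sQ$.

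The restrictions of $\widetilde{\Phi}$ to the groups $G_v$ take values in $U$. They give an element
\[
\theta(f) \in \prod_{v \in \sV} Z^1(G_v, U),
\]
which is well defined modulo the restrictions of cocycles in $Z^1(G, U)$ that vanish at all $\tau_q$. As a map to this quotient, $\theta$ is additive, since lifts can be added in the Baer sum of two extensions.

If $\theta(f) = 0$, we can choose $\widetilde{\Phi}$ in $Z_{\sQ}(\mathscr{E})$. Universality then gives a map $\sM_{\sQ} \to \mathscr{E}$ sending $e_q$ to $\tilde e_q$. So $\sM_1 \to \mathscr{E}$ kills $\sN$, which means that $f = 0$. We conclude that
\[
\dim_{\FF_2} \Hom_{\Lambda}(\sN, U) \,\le\, \rho := \sum_{v \in \sV} \dim_{\FF_2} Z^1(G_v, U).
\]

Choose $\rho$ elements of $\sN$ such that no nonzero $f$ vanishes on all of them. The elements $2$ and $t_q - 1$ of $\Lambda$ are central and nilpotent, so every simple $\Lambda$-module is a simple $\FF_2[\Gamma]$-module and embeds in $U$. The quotient of $\sN$ by the chosen elements therefore has no simple quotient, and it is zero.
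\end{proof}

\subsection{Specializing to a twist}

For $Q \subseteq \sQ$, put $\chi_Q = \prod_{q \in Q} \chi_q$. Write $\alpha \mapsto \alpha(Q)$ for the homomorphism $\Lambda \to R$ that is the identity on $R$, sends $t_q$ to $-1$ for $q \in Q$, and sends the other $t_q$ to $1$.

Let $W$ be a finite $R$-module. Its twist $W^{\chi_Q}$ is a $\Lambda$-module through this homomorphism. Let $Z(W, Q)$ be the group of cocycles in $Z_{\sQ}(W^{\chi_Q})$ that are unramified outside $\sV \cup Q$. Equivalently, these are the cocycles that vanish at $\tau_q$ for $q \in \sQ \setminus Q$. Proposition \ref{prop:present} and universality give the following description.

\begin{cor}
\label{cor:cocycles}
The map $\phi \mapsto (\phi(\tau_p))_{p \in Q}$ identifies $Z(W, Q)$ with the group of $u \in W^Q$ such that
\[
2 \sum_{p \in Q} D_{qp}(Q)\, u_p = 0 \ \text{ for } q \in Q
\quad\text{and}\quad
\sum_{p \in Q} r_{ip}(Q)\, u_p = 0 \ \text{ for } i \in [\rho].
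\]
The cocycle corresponding to $u$ satisfies $\phi(\sigma_q) = \sum_{p \in Q} D_{qp}(Q)\, u_p$.
\end{cor}

\begin{prop}
\label{prop:selmer}
Let $C$ be $A$ or $B$, let $1 \le i \le k + 1$, and put $W = C[2^i]$. Then
\[
\log_2 \#\Sel_{2^i}(C^{\chi_Q}) \,=\, \log_2 \#\ker\left(\big(D_{qp}(Q)\big)_{q, p \in Q} \colon W^Q \to W^Q\right) + O(1).
\]
\end{prop}

\begin{proof}
Take $q \in Q$. On $C^{\chi_Q}[2^{\infty}]$, the element $\tau_q$ acts as $-1$, and $\sigma_q$ fixes the $2^{i+1}$-torsion. So the $2$-primary torsion of $C^{\chi_Q}(K_q)$ is $C[2]$. Since $q$ is odd, this subgroup surjects onto $C^{\chi_Q}(K_q)/2^i$. The cocycles representing the local Kummer image are thus the maps $g \mapsto gP - P$ with $P \in C[2^{i+1}]$. Such a map sends $\tau_q$ to $-2P$ and $\sigma_q$ to $0$. So the Selmer condition at $q$ is exactly $\phi(\sigma_q) = 0$.

Outside $\sV \cup Q$, the Selmer condition is that $\phi$ be unramified. Among the cocycles representing Selmer classes, those that are zero on every $G_v$ with $v \in \sV$ form a subgroup of index at most $\prod_{v \in \sV} \#Z^1(G_v, W)$. This subgroup is
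\[
\{\phi \in Z(W, Q) \,:\, \phi(\sigma_q) = 0 \text{ for all } q \in Q\}.
\]
Corollary \ref{cor:cocycles} identifies it with a subgroup of index at most $(\#W)^{\rho}$ in the kernel of the proposition. There are at most $\#W$ coboundaries, so the result follows.
\end{proof}

Our last result in this section is the reciprocity law.

\begin{prop}
\label{prop:reciprocity}
Take $0 \le j < k$, and put $W = \cO/2^{j+1}\cO$. For $\phi, \phi' \in Z(W, Q)$, we have
\[
\sum_{q \in Q} \Big( \phi(\tau_q)^* \phi'(\sigma_q) + \phi(\sigma_q)^* \phi'(\tau_q) \Big) = 0 \quad\text{in } \cO/2^{j+1}\cO.
\]
\end{prop}

\begin{proof}
The pairing $(u, u') \mapsto u^* u'$ on $W^{\chi_Q}$ is equivariant if $G_K$ acts on its target by $\epsilon$. With this action, the target is a direct sum of copies of $\mu_{2^{j+1}}$. The local invariants of $\phi \cup \phi'$ sum to zero in each coordinate. They are zero at the places of $\sV$ and outside $\sV \cup Q$. It remains to compute them at $q \in Q$.

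Put $u = \phi(\tau_q)$ and $w = \phi(\sigma_q)$, so $2w = 0$. On $G_q$, we can write $\phi = \phi_1 + \phi_2$. Here $\phi_1$ takes the value $0$ on $\ker \chi_Q$ and the value $u$ elsewhere, and $\phi_2$ is the unramified homomorphism sending $\sigma_q$ to $w$. Decompose $\phi'$ in the same way.

The class $\phi_2 \cup \phi_2'$ is unramified, hence zero. The class $\phi_1 \cup \phi_1'$ is inflated from the quadratic extension of $K_q$ cut out by $\chi_Q$. Its coordinates are classes of cyclic algebras $(\chi_Q, \zeta)$ with $\zeta \in \mu_{2^{j+1}}$. They vanish because every such $\zeta$ is a square in $K_q$.

The two mixed terms factor through pairings between the trivial $G_q$-modules $W/2W$ and $W[2]$. The cup product of a ramified quadratic character with the nontrivial unramified quadratic character has invariant $1/2$. So the mixed terms have invariants $u^* w'$ and $w^* u'$. These elements are killed by $2$, so no choice of sign or root of unity affects them.
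\end{proof}

\section{Building a grid of twists}
\label{sec:grids}

\subsection{Cylinder intersections}

The following terminology comes from \cite{BNS}. A subset of $[E]^r$ is a \emph{cylinder} if membership in it is independent of one of the $r$ coordinates. A \emph{cylinder intersection} is an intersection of cylinders. The next lemma plays the role of the combinatorial result in \cite[Section 7.1]{Smi}.

\begin{lem}
\label{lem:random}
Fix a nonempty finite set $V$, an integer $r \ge 2$, and $\eta > 0$. For all sufficiently large $E$, there is a function $g\colon [E]^r \to V$ such that
\[
\#\left(Y \cap g^{-1}(v)\right) \,\ge\, \frac{\#Y}{\#V} - \eta E^r
\]
for every $v \in V$ and every cylinder intersection $Y$.
\end{lem}

\begin{proof}
Choose $g$ uniformly at random. For given $Y$ and $v$, Hoeffding's inequality \cite{Hoe} bounds the probability of failure by $\exp(-2\eta^2 E^r)$. Every cylinder intersection is an intersection of $r$ cylinders, one for each coordinate. So there are at most $2^{rE^{r-1}}$ choices of $Y$, and a union bound gives the lemma.
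\end{proof}

\begin{notat}
\label{notat:grid}
Fix $m \ge 1$, and put
\[
\Spre = [k], \qquad \Smain = \{k+1, \dots, k+m\}, \qquad S = \Spre \cup \Smain.
\]
Let $V_0$ be the augmentation ideal of $R/2R = \FF_2[\Gamma]$, and put $V_j = R/2R$ for $1 \le j \le k$.

Take $\eta > 0$, to be chosen later in terms of $m$ and Notation \ref{notat:setup}. Choose $E$ and functions
\[
g_j\colon [E]^{j+2} \to V_j \qquad (0 \le j \le k)
\]
satisfying Lemma \ref{lem:random}. Lift them to functions $\tilde g_j$ with values in $R$, with $\tilde g_0$ taking values in the augmentation ideal of $R$.
\end{notat}

\subsection{Choosing the primes}

Every $\alpha \in \Lambda$ has a unique expansion
\[
\alpha = \sum_{P \subseteq \sQ} \alpha^{P} \prod_{p \in P} (t_p - 1) \quad\text{with } \alpha^P \in R.
\]
Its specializations are given by
\begin{equation}
\label{eq:expand}
\alpha(Q) = \sum_{P \subseteq Q} (-2)^{\#P} \alpha^P.
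\end{equation}

\begin{prop}
\label{prop:grid}
There are disjoint sets of primes $(X_s)_{s \in S}$, each labeled by $[E]$, whose union $\sQ$ is unlinked and admits representatives $D_q$ with the following property. For all $x \in \prod_{s \in S} X_s$, all $a < b$ in $\Smain$, and all $0 \le j \le k$, we have
\[
\left(D_{x_b x_a}\right)^{\{x_1, \dots, x_j\}} \equiv g_j(x_1, \dots, x_j, x_a, x_b) \mod 2R.
\]
Here each prime in the argument of $g_j$ stands for its label.
\end{prop}

\begin{proof}
We choose the primes one at a time, filling the sets $X_s$ in increasing order of $s$. Let $\sQ'$ be the set of primes chosen so far, let $\Lambda'$ be its ring, and put $\Phi = \Phi_{\sQ'}$. Let $H$ be the intersection of $G_{F_1}$ with the kernels of the $\chi_p$ for $p \in \sQ'$.

The group $H$ is normal in $G_K$ and acts trivially on $\sM_{\sQ'}$. So $\Phi$ restricts to a $G_K$-equivariant homomorphism on $H$, and $\Phi(H)$ is a $\Lambda'$-submodule.

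For $p \in \sQ'$ and $h \in G_K$, the commutator $h \tau_p h^{-1} \tau_p^{-1}$ lies in $H$. The cocycle identity gives
\[
\Phi\left(h \tau_p h^{-1} \tau_p^{-1}\right) = (h - 1) e_p - (t_p - 1) \Phi(h).
\]
We apply this with $h$ in the group generated by the $G_v$ for $v \in \sV$, and also with $h = \tau_{p'}$. It shows that $\Phi(H)$ contains the images of
\begin{equation}
\label{eq:available}
(\gamma - 1) e_p \quad\text{and}\quad f_{p', p} := (t_{p'} - 1) e_p - (t_p - 1) e_{p'}
\end{equation}
for all $\gamma \in \Gamma$ and $p, p' \in \sQ'$.

Suppose the next prime is to lie in $X_b$ and have label $l$. If $b \in \Spre$, put $D' = 0$. Otherwise, put
\[
D' = \sum_{k < a < b}\ \sum_{p \in X_a} \Bigg( \tilde g_0(p, l)\, e_p + \sum_{j=1}^{k}\ \sum_{p_1, \dots, p_j} \tilde g_j(p_1, \dots, p_j, p, l) \prod_{i=2}^{j} (t_{p_i} - 1) \cdot f_{p_1, p} \Bigg),
\]
where $p_i$ runs over $X_i$. By \eqref{eq:available}, the element $D'$ represents $\Phi(h)$ for some $h \in H$.

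Apply the Chebotarev density theorem to the finite Galois extension of $K$ cut out by $F_1$, the characters $\chi_p$, and $\Phi$. We obtain a new prime $q$ and a decomposition group at $q$ whose Frobenius element agrees with $h$ on this extension. Then $q$ is admissible, $\sQ' \cup \{q\}$ is unlinked by \eqref{eq:quadrec}, and $D'$ represents $\Phi(\sigma_q)$.

Once all the primes have been chosen, we use Lemma \ref{lem:lift} to lift each $D'$ to a representative $D_q$ of $\Phi_{\sQ}(\sigma_q)$. The map $\mathrm{pr}$ preserves the coefficients $(D_{qp})^P$ with $p \in \sQ'$ and $P \subseteq \sQ'$. So the required coefficients can be read from $D'$, and they are the values of the $\tilde g_j$.
\end{proof}

\begin{notat}
\label{notat:matrix}
Fix primes and representatives as in Proposition \ref{prop:grid}, and fix relations $r_i$ as in Proposition \ref{prop:present}. Put $X = \prod_{s \in S} X_s$. For $x \in X$ and $J \subseteq S$, write $x_J = \{x_s : s \in J\}$.

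For $a, b \in S$ and $i \in [\rho]$, define functions from $X$ to $R$ by
\begin{align*}
M_{ba}(x) &= D_{x_b x_a}(x_S), & M^J_{ba}(x) &= \left(D_{x_b x_a}\right)^{x_J},\\
N_{ia}(x) &= r_{i x_a}(x_S), & N^J_{ia}(x) &= \left(r_{i x_a}\right)^{x_J}.
\end{align*}
We call $M^J_{ba}$ and $N^J_{ia}$ the \emph{coefficient functions of level} $\#J$.
\end{notat}

We will use four properties of these functions.
\begin{enumerate}
\item[(P1)] By \eqref{eq:expand}, we have $M_{ba} = \sum_J (-2)^{\#J} M^J_{ba}$ and $N_{ia} = \sum_J (-2)^{\#J} N^J_{ia}$.
\item[(P2)] The function $M^J_{ba}$ depends only on the coordinates in $J \cup \{a, b\}$, and $N^J_{ia}$ depends only on those in $J \cup \{a\}$.
\item[(P3)] For $a < b$ in $\Smain$ and $0 \le j \le k$, we have
\[
M^{[j]}_{ba}(x) \equiv g_j(x_1, \dots, x_j, x_a, x_b) \mod 2R.
\]
\item[(P4)] The reduction of every $M_{ba}(x)$ modulo $2R$ lies in $V_0$.
\end{enumerate}
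For (P4), regard $\chi_p$ as an element of $Z_{\sQ}(\FF_2)$. Its value at $\sigma_q$ is the image of $D_{qp}$ under the augmentation $\Lambda \to \FF_2$. This is zero because $\sQ$ is unlinked.

\section{Prescribing the matrix}
\label{sec:digits}

A matrix with rows and columns indexed by $\Smain$ is \emph{block constant} for a partition of $\Smain$ if each entry depends only on the parts containing its row and its column. Define a matrix $\Xi$ on $\Smain$ by
\[
\Xi_{ba} = \begin{cases} \xi & \text{if } b = a + 1,\\ 0 & \text{otherwise.} \end{cases}
\]
Note that $\Xi$ is divisible by $2$ and that $\pi(\Xi)$ is divisible by $2^k$.

\begin{prop}
\label{prop:digits}
Suppose $\eta$ is sufficiently small. Then there is a point $x \in X$, a partition of $\Smain$ into a bounded number of parts, and a matrix $L$ over $R$ that is block constant for this partition, such that
\begin{alignat*}{2}
M_{ba}(x) &= \Xi_{ba} + L_{ba} &&\quad\text{for all } a \le b \text{ in } \Smain,\\
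\pi\big(M_{ba}(x)\big) &\equiv \pi(L_{ba}) \bmod 2^k &&\quad\text{for all } a, b \text{ in } \Smain.
\end{alignat*}
In particular, the bound on the number of parts does not depend on $m$.
\end{prop}

\subsection{Proposition \ref{prop:digits} implies Theorem \ref{thm:separate}}

Take $x$ and $L$ from the proposition, and put $\chi = \chi_{x_S}$. Then $\omega(\chi) = m + k$. Let $M'$ be the matrix on $\Smain$ with entries $M_{ba}(x) - L_{ba}$.

Take $W = C[2^i]$ as in Proposition \ref{prop:selmer}. Consider the vectors in $W^S$ that are zero on $\Spre$, have sum zero on each part of the partition, and are killed by the rows of $M(x)$ indexed by $\Spre$. They form a subgroup of bounded index in both $W^S$ and $W^{\Smain}$. On this subgroup, $M(x)$ and $M'$ have the same kernel. So Proposition \ref{prop:selmer} gives
\begin{equation}
\label{eq:final}
\log_2 \#\Sel_{2^i}(C^{\chi}) \,=\, \log_2 \#\ker\left(M' \text{ on } W^{\Smain}\right) + O(1).
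\end{equation}

Every entry of $M'$ kills $A[2^k]$, so
\begin{equation}
\label{eq:Alower}
\log_2 \#\Sel_{2^k}(A^{\chi}) = 2km \dim A + O(1).
\end{equation}
For the upper bounds, suppose $u$ is in the kernel of $M'$. For $k + 1 < b \le k + m$, row $b$ gives
\[
\xi u_{b-1} = -\sum_{a > b} M'_{ba} u_a.
\]
Choosing the coordinates of $u$ in decreasing order, we see that the kernel has order at most $\#W \cdot (\#W[\xi])^{m-1}$, where $W[\xi]$ is the kernel of $\xi$ on $W$. For $W = B[2^k]$ we have $W[\xi] = B[2^n]$, and for $W = A[2^{k+1}]$ we have $W[\xi] = A[2^k]$. So \eqref{eq:final} gives
\begin{align}
\log_2 \#\Sel_{2^k}(B^{\chi}) &\le 2nm \dim B + O(1), \nonumber\\
\log_2 \#\Sel_{2^{k+1}}(A^{\chi}) &\le 2km \dim A + O(1). \label{eq:Aupper}
\end{align}

Finally, we have
\[
\#\Sel_{2^i}(A^{\chi}) = \#\big(A^{\chi}(K)/2^i A^{\chi}(K)\big) \cdot \#\Sha(A^{\chi})[2^i].
\]
Passing from $i = k$ to $i = k + 1$ multiplies the right side by at least $2^{\rank A^{\chi}(K)}$. By \eqref{eq:Alower} and \eqref{eq:Aupper}, the rank is bounded. So $A^{\chi}(K)/2^k A^{\chi}(K)$ has bounded order, and \eqref{eq:Alower} gives the required lower bound for $\Sha(A^{\chi})[2^k]$. \qed

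\subsection{The proof of Proposition \ref{prop:digits}}

For $0 \le j \le k + 1$, we will construct a subset $Y_j$ of $X$ and a matrix $L^{(j)}$ on $\Smain$ with the following properties.
\begin{enumerate}
\item[(a)] The set $Y_j$ is defined by conditions on the values of individual coefficient functions of level less than $j$. Its density in $X$ is at least some $\delta_j > 0$ that depends only on $m$ and Notation \ref{notat:setup}.
\item[(b)] The matrix $L^{(j)}$ is block constant for a partition with a bounded number of parts.
\item[(c)] On $Y_j$, we have $M_{ba} \equiv \Xi_{ba} + L^{(j)}_{ba} \bmod 2^j$ for all $a \le b$ in $\Smain$.
\item[(d)] On $Y_j$, we have $\pi(M_{ba}) \equiv \pi\big(L^{(j)}_{ba}\big) \bmod 2^{\min(j, k)}$ for all $a, b$ in $\Smain$.
\end{enumerate}
Any point of $Y_{k+1}$ then proves the proposition. We start with $Y_0 = X$ and $L^{(0)} = 0$. Now take $j \le k$, and suppose that $Y_j$ and $L^{(j)}$ have been constructed.

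To \emph{freeze} a coefficient function will mean to replace the current subset of $X$ by its largest intersection with a level set of that function. This divides the density by at most $\#R$.

\medskip\noindent\emph{Step 1: freezing the uncontrolled terms.}
Starting from $Y_j$, freeze the following functions:
\begin{itemize}
\item all coefficient functions of level less than $j$;
\item all $N^J_{ia}$ of level $j$;
\item all $M^J_{ba}$ of level $j$ with $a, b \in \Smain$, except those with $J = [j]$ and $a \ne b$.
\end{itemize}
By (P1), all the $M_{ba}$ are now constant modulo $2^j$. The $N_{ia}$, and the $M_{aa}$ with $a \in \Smain$, are constant modulo $2^{j+1}$.

Refine the partition in (b) to a partition $\mathscr{P}$ such that the residues
\begin{equation}
\label{eq:types}
M_{sa} \bmod 2^j \quad (s \in \Spre) \qquad\text{and}\qquad N_{ia} \bmod 2^{j+1} \quad (i \in [\rho])
\end{equation}
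depend only on the part containing $a$. This multiplies the number of parts by at most $(\#R)^{k + \rho}$. Choose one element of each part and call it an \emph{anchor}. Write $a^{\circ}$ for the anchor in the part containing $a$.

Next, freeze $M^{[j]}_{ba}$ for all $a, b \in \Smain$ such that $a$ or $b$ is an anchor. Call the resulting set $Y$. Refine $\mathscr{P}$ to a partition $\mathscr{P}'$ in which each anchor is a part by itself, and such that the residues modulo $2^{j+1}$ of
\[
M_{aa}, \qquad M_{ac} - \Xi_{ac}, \qquad M_{ca} - \Xi_{ca} \qquad (c \text{ an anchor})
\]
depend only on the part containing $a$. These residues are constant on $Y$. The number of anchors is bounded, so $\mathscr{P}'$ can be taken to have a bounded number of parts.

\medskip\noindent\emph{Step 2: reciprocity.}
In this step we assume $j < k$. By (d), and since $\cO$ is torsion-free, there are unique functions $H_{ba}\colon Y \to \cO/2\cO$ with
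\[
\pi\big(M_{ba} - L^{(j)}_{ba}\big) \equiv 2^j H_{ba} \mod 2^{j+1}.
\]
Put $T_{ba} = H_{ba} + H_{ab}^*$. We claim that the matrix $T$ is constant on $Y$ and is block constant for $\mathscr{P}'$.

Fix $x \in Y$, and put $W = \cO/2^{j+1}\cO$. For $a \in \Smain$, let $u^a \in W^S$ be the standard basis vector at $a$ minus the standard basis vector at $a^{\circ}$. By \eqref{eq:types}, the vector $u^a$ is killed by each row of $N(x)$, and the coordinates of $M(x) u^a$ indexed by $\Spre$ are divisible by $2^j$. The columns of $L^{(j)}$ at $a$ and $a^{\circ}$ agree, so the coordinate of $M(x) u^a$ at $b \in \Smain$ is
\[
2^j \left(H_{ba} - H_{ba^{\circ}}\right).
\]
Corollary \ref{cor:cocycles} now shows that $u^a$ comes from a cocycle in $Z(W, x_S)$.

Apply Proposition \ref{prop:reciprocity} to the cocycles for $u^b$ and $u^a$. After dividing by $2^j$, we obtain
\[
T_{ba} = T_{ba^{\circ}} + T_{b^{\circ}a} + T_{b^{\circ}a^{\circ}} \quad\text{for all } a, b \in \Smain,
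\]
including $a = b$. Every term on the right has an anchor as one of its indices. Since $\pi(\Xi) \equiv 0 \bmod 2^{j+1}$, the construction of $Y$ and $\mathscr{P}'$ gives the claim.

\medskip\noindent\emph{Step 3: choosing the next digit.}
For parts $I, I'$ of $\mathscr{P}'$ that are not anchors, we define $\kappa(I, I') \in V_j$ as follows.

By (c), there is a unique $\kappa(I, I) \in R/2R$ such that
\[
M_{aa} \equiv L^{(j)}_{aa} + 2^j \kappa(I, I) \mod 2^{j+1} \quad\text{for } a \in I.
\]
If $j = 0$, this lies in $V_0$ by (P4).

Now take an unordered pair of distinct parts $I, I'$. If $j = k$, put $\kappa(I, I') = \kappa(I', I) = 0$. If $j < k$, choose $b \in I$, $a \in I'$, and $x \in Y$, and take $\kappa(I, I')$ and $\kappa(I', I)$ to be lifts of $H_{ba}(x)$ and $H_{ab}(x)$ to $V_j$. For $j = 0$, such lifts exist by (P4).

When $j < k$, Step 2 gives
\begin{equation}
\label{eq:kappa}
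\pi\big(\kappa(I, I')\big) + \pi\big(\kappa(I', I)\big)^* = T_{ba} \quad\text{in } \cO/2\cO \quad\text{for all } b \in I,\ a \in I'.
\end{equation}
This also holds for $I = I'$, since in that case $T_{ba} = T_{aa} = H_{aa} + H_{aa}^*$.

Choose a matrix $L^{(j+1)}$ that is block constant for $\mathscr{P}'$ and satisfies
\[
L^{(j+1)}_{ba} \equiv
\begin{cases}
M_{ba} - \Xi_{ba} & \text{if } a \text{ or } b \text{ is an anchor},\\
L^{(j)}_{ba} + 2^j \kappa(I, I') & \text{if } b \in I \text{ and } a \in I' \text{ are not anchors}
\end{cases}
\mod 2^{j+1}.
\]
This is possible by the definition of $\mathscr{P}'$, and it gives (b) for $j + 1$. On $Y$, conditions (c) and (d) for $j + 1$ already hold on the diagonal and whenever $a$ or $b$ is an anchor.

\medskip\noindent\emph{Step 4: attaining the digit.}
Take $a < b$ in $\Smain$, neither of which is an anchor. By (P1), (P3), and Step 1, the function
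\[
M_{ba}(x) - 2^j g_j(x_1, \dots, x_j, x_a, x_b) \mod 2^{j+1}
\]
is constant on $Y$. Since (c) holds for $j$, condition (c) for $j + 1$ at this entry is equivalent on $Y$ to an equation
\begin{equation}
\label{eq:target}
g_j(x_1, \dots, x_j, x_a, x_b) = v_{ba}
\end{equation}
for a certain $v_{ba} \in R/2R$. This element lies in $V_j$. Indeed, this is only a condition for $j = 0$, and then $v_{ba}$ is a value of $\kappa$ because $\Xi$ is divisible by $2$.

We impose the equations \eqref{eq:target} one pair at a time. When we reach $(a, b)$, each condition imposed so far is independent of at least one of the $j + 2$ coordinates in $[j] \cup \{a, b\}$. This follows from (P2):
\begin{itemize}
\item A coefficient function of level less than $j$ depends on at most $j + 1$ coordinates. So does each $N^J_{ic}$ or $M^J_{cc}$ of level $j$.
\item A function $M^J_{b'a'}$ of level $j$ with $a', b' \in \Smain$ and $J \ne [j]$ omits a coordinate in $[j]$.
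\item A function $M^{[j]}_{b'a'}$ with $\{a', b'\} \ne \{a, b\}$ omits $a$ or $b$.
\end{itemize}
After fixing the coordinates outside $[j] \cup \{a, b\}$, the current set is therefore a cylinder intersection. Apply Lemma \ref{lem:random} and sum over the fixed coordinates. If the current set has density $\delta$, we find that imposing \eqref{eq:target} leaves density at least $\delta/\#V_j - \eta$.

Let $Y_{j+1}$ be the set left after treating every pair. The number of conditions imposed in the whole construction is at most a constant depending only on $m$ and Notation \ref{notat:setup}. It does not depend on $E$. So $\eta$ can be chosen in advance to make (a) hold at every stage. Condition (c) holds by construction.

It remains to check (d) when $a$ and $b$ are distinct and are not anchors. If $j = k$, it follows from (d) for $j$, since $L^{(k+1)}_{ba} \equiv L^{(k)}_{ba} \bmod 2^k$.

Suppose $j < k$, and take $a < b$ with $b \in I$ and $a \in I'$. Since $\pi(\Xi) \equiv 0 \bmod 2^{j+1}$, condition (c) gives $H_{ba} = \pi(\kappa(I, I'))$ on $Y_{j+1}$. By \eqref{eq:kappa}, we then have
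\[
H_{ab} \,=\, T_{ab} + H_{ba}^* \,=\, \pi\big(\kappa(I', I)\big).
\]
These two identities are condition (d) at the entries $(b, a)$ and $(a, b)$. This completes the induction. \qed

\end{document}
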